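\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathbf s}\newcommand{\n}{\mathbf n}\newcommand{\ba}{\mathbf a}
\newcommand{\Sg}{\mathfrak S}\newcommand{\Or}{\mathcal O}\newcommand{\Ad}{\mathrm{Ad}\,}
\begin{document}

\title[Higher moments and exceptional groups]{Higher moments of $L$-functions and Eisenstein series on exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Dirichlet series of the correlation $\tau_{r_1}(a)\tau_{r_2}(b)\tau_{r_3}(a+b)$, with canonical local factors, is identified with a Fourier coefficient of an Eisenstein series of type $D$ or $E$. The groups $E_6$, $E_7$, $E_8$ give the analytic continuation of generating series, over all levels, for the fifth, sixth and seventh moments of modular $L$-functions of large fixed weight. With local correction factors included, these moments have asymptotic formulae with square-root error terms and better. The same holds for the sixth moment of Dirichlet $L$-functions.
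\end{abstract}
\maketitle

\section{Introduction}

\subsection{A master formula}
Quadratic Dirichlet $L$-functions are Fourier coefficients of an Eisenstein series of half-integral weight, and for this reason their first moment has a generating series that continues to the whole plane. This observation grew into the theory of Weyl group multiple Dirichlet series, which reaches the third moment \cite{DGH, CG}. In this paper we find Eisenstein series that do the same for modular forms of all levels and for Dirichlet characters of all moduli. They live on exceptional groups, and they reach the seventh moment.

Our starting point is the reciprocity formula of Blomer and Khan \cite{BK},
$$\sum_{f\text{ of level }q}L(1/2,f)^4\lambda_f(\ell)\rightsquigarrow\sum_{f\text{ of level }\ell}L(1/2,f)^4\lambda_f(q),$$
and their question whether identities of this kind come from one master formula. Consider, informally, the sum
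$$\sum_{x_1+x_2+x_3=0}\tau_{r_1}(x_1)\tau_{r_2}(x_2)\tau_{r_3}(x_3)H(x),$$
possibly with divisibility conditions on the $x_i$. It is a moment of Dirichlet $L$-functions when one $r_i$ equals $1$, and a moment of modular $L$-functions when two of them equal $2$. A reciprocity formula arises when it can be read in two ways. The triple $(1,1,1)$ underlies Conrey's formula \cite{Co}, the triple $(1,2,2)$ Motohashi's \cite{Mo}, and $(2,2,2)$ the formula above. We will show that the sum is a Fourier coefficient on the group whose Dynkin diagram is a star with arms $r_1,r_2,r_3$, so that it has a whole Weyl group of symmetries.

Let $\mathbf r=(r_1,r_2,r_3)$ with $r_i\geq2$ and $\sum 1/r_i>1$. The diagram has a central node $0$ and arms $(i,1),\dots,(i,r_i-1)$, and we abbreviate $(i,1)$ to $i$. It is of type $D_n$, $E_6$, $E_7$ or $E_8$. Let $\s=(s_\nu)$ have one complex coordinate for each node, and put $s_\alpha=\sum m_\nu s_\nu$ for a root $\alpha=\sum m_\nu\alpha_\nu$. The Weyl group $W$ is generated by the reflections $\varrho_\nu\s=\s-s_\nu\alpha_\nu$, which negate $s_\nu$ and add it to the neighbouring coordinates.

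Let $V$ be the plane $x_1+x_2+x_3=0$. Let $H$ be a smooth even function on $V(\R)\setminus\{0\}$, homogeneous of degree $-1-s_0$. As $\s$ varies we keep its restriction to the unit circle fixed. Put
\begin{equation}\label{Z}
Z(\s,H)=\sum_{\substack{x\in V(\Z)/\pm1\\ x\text{ primitive}}}H(x)\prod_p\Phi_p(x;\s),\qquad \Re s_\nu>1.
\end{equation}
The factor $\Phi_p$ is a rational function of $p$ and the $p^{-s_\nu}$, given by the finite formula \eqref{finite}. It is the $p$-part of a product of three shifted divisor functions, up to an error of order $p^{-1-s_0}$.

\begin{theorem}\label{thm1}
{\rm a)} The series $Z(\s,H)$ is $\prod_{\alpha>0}\zeta(1+s_\alpha)$ times a Fourier coefficient, attached to the subregular nilpotent orbit, of a Borel Eisenstein series on the split simply connected group with the given diagram; see \eqref{unfold}.

{\rm b)} The function $\prod_{\alpha>0}(s_\alpha-1)Z(\s,H)$ is entire. For every $B$ there is $A$ such that it is $O((1+|\s|)^A\|H\|_{C^A})$ in $|\Re\s|\leq B$.

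{\rm c)} We have $Z(\s,H)=Z(\varrho_0\s,\widehat H)$, where $\widehat H$ is the symplectic Fourier transform. If $H$ vanishes near the three lines $x_i=0$, then
$$Z(\s,H)=Z(\varrho_i\s,|x_i|^{-s_i}H)=Z(\varrho_{(i,j)}\s,H),\qquad j\geq2.$$
\end{theorem}

By density, b) extends to functions $H$ of class $C^A$. We work with Borel Eisenstein series only, and do not treat the reciprocity formulae that involve a cusp form on ${\rm GL}(3)$ or ${\rm GL}(4)$.

\subsection{Applications}
Let $\mathcal B^*_\kappa(q)$ be the set of newforms of even weight $\kappa$ for $\Gamma_0(q)$. At an individual prime level, asymptotic formulae are known up to the fourth moment \cite{KMV}, and there are upper bounds for the fifth \cite{KY, BK, Ya}. Summing over the level lengthens one arm of the diagram, and turns the type $D_k$ of the $k$-th moment into $E_{k+1}$.

Fix $k\in\{5,6,7\}$. As in \cite{DGH} and \cite{BK}, an exact formula requires local correction factors. Ours are defined in \eqref{Sp}.

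\begin{lemma}\label{lem1}
For $f\in\mathcal B_\kappa^*(q)$, the factor $\Sg_p(f,w)$ is a power series in $p^{-w}$ that depends only on $k$, $p$ and the local component of $f$ at $p$. For $\Re w\geq0$ we have, with absolute implied constants,
$$\Sg_p(f,w)=1+O(p^{-1-\Re w})\quad(p\nmid q),\qquad \Sg_p(f,w)=1+O(p^{-1})\quad(p\mid q).$$
\end{lemma}

Write $\prod_p\Sg_p(f,w)=\sum_dP_d(f)d^{-1-w}$, so that $P_d(f)\ll(qd)^\varepsilon d/{\rm rad}(d)$. Define
$$\mathcal M_k(N)=\sum_{qd=N}\sum_{f\in\mathcal B^*_\kappa(q)}\frac{L(1/2,f)^k}{L(1,\Ad f)}P_d(f),\qquad \mathscr Z_k(w)=\sum_{N\geq 1}\frac{\mathcal M_k(N)}{N^{1+w}}.$$
For prime $N$ the newforms of level $N$ have $P_1(f)=1+O(1/N)$, and those of level one contribute $O_\kappa(1)$. So $\mathcal M_k(N)$ extends the usual harmonic moment from primes to all integers.

\begin{theorem}\label{thm2}
Let $k\in\{5,6,7\}$ and $B\geq1$, and let $\kappa$ be sufficiently large in terms of $B$. Then the functions
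$$(w-1)^{16}\mathscr Z_5(w),\quad (w-1)^{32}(w-\tfrac12)\mathscr Z_6(w),\quad (w-1)^{64}(w-\tfrac12)^{14}\mathscr Z_7(w)$$
continue holomorphically to $\Re w\geq-B$, with polynomial growth in vertical strips. In particular, for $\Psi\in C_c^\infty(0,\infty)$ there are polynomials $R_1,R_2$ such that
$$\sum_N\mathcal M_k(N)\Psi(N/Q)=Q^2R_1(\log Q)+Q^{3/2}R_2(\log Q)+O(Q^{1-B}).$$
Here $R_2=0$ if $k=5$, and $R_2$ is constant if $k=6$.
\end{theorem}

The family has $\asymp Q^2$ members. A square-root error term corresponds to the half-plane $\Re w>0$, throughout which the product of the correction factors converges absolutely. The diagram becomes affine at $k=8$, as it does at the fourth moment in the quadratic family.

The same groups govern Dirichlet $L$-functions. Let $r\in\{3,4,5\}$. Let $h$ be the Fourier transform of a function in $C_c^\infty(\R)$, and suppose that it vanishes to order at least $5$ at $\pm i/2$. For $\chi$ primitive modulo $q$ we define in Section \ref{last} factors $\Sg_p(\chi,t,w)$ that satisfy the bounds of Lemma \ref{lem1}. With $P_d(\chi,t)$ as before, put
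$$\mathcal N_r(N)=\sum_{qd=N}\ \sideset{}{^*}\sum_{\substack{\chi\bmod q\\ \chi(-1)=1}}\int_\R h(t)L(\tfrac12+it,\chi)^3L(\tfrac12-it,\bar\chi)^rP_d(\chi,t)\,dt.$$

\begin{theorem}\label{thm3}
Let $J=2,2,3$ for $r=3,4,5$. The series $\sum_N\mathcal N_r(N)N^{-1-w}$ is meromorphic on $\mathbb C$ with poles at most at $w=1/j$, $j\leq J$. For $\Psi\in C_c^\infty(0,\infty)$ there are polynomials $R_j$ such that for every $B$
$$\sum_N\mathcal N_r(N)\Psi(N/Q)=\sum_{j\leq J}Q^{1+1/j}R_j(\log Q)+O(Q^{-B}).$$
\end{theorem}

The case $r=3$ is the sixth moment. Without correction factors, Conrey, Iwaniec and Soundararajan \cite{CIS} obtained the error $O(Q^{19/10+\varepsilon})$. The case $r=5$ has degree eight. The eighth moment itself, treated in \cite{CLMR}, belongs to the affine diagram $(4,4,2)$.

\begin{theorem}\label{thm4}
Let $J=2,3,4,6$ for $\mathbf r$ of type $D_n,E_6,E_7,E_8$. The function $\tau_{\mathbf r}(a,b)$ defined in \eqref{tau} equals $\tau_{r_1}(a)\tau_{r_2}(b)\tau_{r_3}(a+b)$ if $(a,b)=1$, and is $O((ab)^\varepsilon d/{\rm rad}(d))$ if $(a,b)=d$. For $\Psi\in C_c^\infty((0,\infty)^2)$ there are polynomials $R_j$ such that for every $B$
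$$\sum_{a,b}\tau_{\mathbf r}(a,b)\Psi\Big(\frac aQ,\frac bQ\Big)=\sum_{j\leq J}Q^{1+1/j}R_j(\log Q)+O(Q^{-B}).$$
\end{theorem}

Correlations of type $D$ are accessible to the spectral theory of ${\rm GL}(2)$; see \cite{Bl, HKLW}.

These results have limits. We do not evaluate the polynomials $R_j$. We do not sieve out the correction factors, as is done in \cite{DW} for the quadratic family at the price of a larger error term. No new bound at an individual level follows.

\subsection{The methods}
Whittaker coefficients of our Eisenstein series are Euler products. The subregular coefficient omits a single root subgroup from the integration, the one at the branch node. It therefore unfolds to a sum over $\mathbb P^1(\Q)$ with three special points, one for each arm. Subregular coefficients on $G_2$ were computed by Jiang and Rallis \cite{JR}, and a resemblance between moments and Eisenstein series was pointed out by Beineke and Bump \cite{BB}.

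We compute the local integrals by adapting the method of Casselman and Shalika \cite{CS}, in the recursive form of \cite{BBL}. The continuation uses rank one functional equations and Bochner's theorem, as in \cite[Appendix I]{La} and \cite{DGH}. The link with modular forms is Jacquet's relative trace formula \cite{Ja, RR}.

The central reflection is Poisson summation on a lattice of rank two. It is an arithmetic counterpart of Katz's middle convolution, which is related to star-shaped root systems through \cite{CB}. The reflection at the level node corresponds to the switch to a complementary modulus in \cite{CIS, BCL}. The enlargement $D_k\subset E_{k+1}$ is also familiar from del Pezzo surfaces and from gauge theory \cite{Se}.

\subsection{A roadmap}
Section \ref{radial} characterizes $\Phi_p$ by functional equations, and Section \ref{jacquet} constructs it as a $p$-adic integral. Section \ref{eis} proves Theorem \ref{thm1}. Sections \ref{local} and \ref{rtf} match $Z$ with a trace formula, and the last two sections prove the applications.

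\subsection{Notation and conventions}
We write $h_n$ for the complete homogeneous symmetric polynomial, $S$ for the shift $(Su)_n=u_{n+1}$, and $d^\times\eta=d\eta/|\eta|$. A sequence \emph{has roots} $\ba$ if it is annihilated by $\prod_{a\in\ba}(S-a)$. The number $\delta>0$ is sufficiently small. Implied constants may depend on $\mathbf r$, and in the theorems on all data other than the running variables.

\section{Radial functions}\label{radial}

In this section $v$ and $z_\nu$ are indeterminates, later specialized to $1/p$ and $p^{-s_\nu}$. We also allow $r_i=1$, meaning an empty arm. The group $W$ fixes $v$ and acts on monomials by $\varrho z^\beta=z^{\varrho\beta}$. Put
$$y=vz_0,\quad a_{i,j}=z_{(i,1)}\cdots z_{(i,j)},\quad \ba_i'=(a_{i,1},\dots,a_{i,r_i-1}),\quad \ba_i=(1,\ba_i').$$
A \emph{radial function} $\Phi$ is defined on the triples $\n\in\mathbb N_0^3$ with at most one non-zero entry, and takes values in $\Z[z^{\pm1}][[v]]$. We write $\Phi_{i,n}$ for its value at $n_i=n$, and $\Phi_0=\Phi_{i,0}$. After specialization it is a function of primitive $x\in V(\Z_p)$ through $n_i={\rm ord}_p(x_i)$.

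For $\mathbf m\in\mathbb N_0^3$ let $e_{\mathbf m}(\n)=\sum y^d$, summed over $d\geq0$ with $n_i+d\geq m_i$ for all $i$. This counts the multiples $p^dx$ in the lattice given by $p^{m_i}\mid x_i$. We write $e_0$ and $e_{i,m}$ if $\mathbf m$ has at most one non-zero entry. Every radial function has a unique $v$-adically convergent expansion
\begin{equation}\label{c}
\begin{gathered}
\Phi=c_0e_0+\sum_i\sum_{m\geq1}c_{i,m}e_{i,m},\\
c_0=(1+2y)\Phi_0-y\sum_i\Phi_{i,1},\qquad c_{i,m}=(1+y)\Phi_{i,m}-\Phi_{i,m-1}-y\Phi_{i,m+1}.
\end{gathered}
\end{equation}
Indeed, the map $\Phi\mapsto c$ is invertible modulo $v$ and sends $e_0,e_{i,m}$ to the unit vectors. Define
$$\sigma_0\Phi=(\varrho_0c_0)e_0+\sum_{i,m}z_0^{-m}(\varrho_0c_{i,m})e_{i,m},\qquad (\sigma_i\Phi)(\n)=z_i^{n_i}\varrho_i\Phi(\n),$$
and $\sigma_\nu=\varrho_\nu$ for the other nodes. For $m_1\geq m_2$ we have $e_{(m_1,m_2,0)}=y^{m_2}e_{1,m_1-m_2}$. Hence
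\begin{equation}\label{em}
\sigma_0e_{\mathbf m}=z_0^{-m_1-m_2-m_3}e_{\mathbf m}\qquad\text{if }\min_i m_i=0.
\end{equation}
We call $\Phi$ \emph{canonical} if it is fixed by all $\sigma_\nu$, takes values in $\Z[z][[v]]$, and has $\Phi_0=1$ at $z=0$.

\begin{lemma}\label{bary}
Let $m\geq1$. Suppose that $F\in\Z[z]$ is fixed by the reflections on the second and third arms, that $\varrho_0F=z_0^mF$, and that $\varrho_1F=z_1^{-m}F$ if $r_1\geq2$. Then $F=0$ in each of the following cases:

{\rm a)} $F$ is fixed by $\varrho_{(1,j)}$ for all $j\geq2$;

{\rm b)} $r_1=3$, $r_2=2$, and $F$ has degree less than $m$ in $z_{(1,2)}$.
\end{lemma}

\textbf{Proof.} Otherwise let $\beta=\sum\beta_\nu\alpha_\nu$ be the mean of the exponents occurring in $F$, so that $\beta_\nu\geq0$. A relation $\varrho_\nu F=z_\nu^{-l}F$ implies $2\beta_\nu-\sum_{\nu'\sim\nu}\beta_{\nu'}=l$. Solving along the arms $i=2,3$ gives $\beta_i=(1-1/r_i)\beta_0$, and the equation at the centre becomes
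$$(1/r_2+1/r_3)\beta_0=\beta_1-m.$$
In case a) the first arm gives $\beta_1=(1-1/r_1)(\beta_0+m)$, so $(\sum1/r_i-1)\beta_0=-m/r_1$. In case b) it gives $2\beta_1=\beta_0+\beta_{(1,2)}+m$, so $2\beta_0/r_3=\beta_{(1,2)}-m$. Both force $\beta_0<0$. \qed

\medskip
For a sequence $b=(b_l)_{l\geq0}$ put
$$\Or[b](\n)=\sum_{d\geq0}y^dh_{n_1+d}(1,z_1)h_{n_2+d}(1,z_2)b_{n_3+d}.$$
Let $X^2=vz_0^2z_1z_2$ and $\mathcal L(X)=(1-\lambda X+X^2)^{-1}=\sum_lU_l(\lambda)X^l$. Define $b^\circ_l\in\Z[z][[v]]$ by
\begin{equation}\label{bcirc}
\sum_lb^\circ_lU_l(\lambda)X^l=\prod_{a\in\ba_3}\mathcal L(aX).
\end{equation}

\begin{lemma}\label{canon}
There is at most one canonical function $\Phi$. It has the following properties.

{\rm a)} Setting the variable at the end of an arm equal to $0$ gives the canonical function of the shorter diagram.

{\rm b)} If $r_3=1$, then $\Phi(\n)=\sum_{d\geq0}y^dh_{n_1+d}(\ba_1)h_{n_2+d}(\ba_2)$.

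{\rm c)} If $r_1=r_2=2$, then $\Phi=\Or[b^\circ]$.

{\rm d)} We have $\Phi_{i,n}\equiv h_n(\ba_i)$ modulo $y$.
\end{lemma}

\textbf{Proof.} Divide the difference of two distinct canonical functions by the largest possible power of $v$ and reduce modulo $v$. This gives a non-zero invariant function $\Psi$ with values in $\Z[z]$, for which $c_0=\Psi_0$ and $c_{i,m}=\Psi_{i,m}-\Psi_{i,m-1}$. The polynomial $\Psi_0$ is $W$-invariant, hence constant (apply the long element), hence zero. If $\Psi_{i,m-1}=0$, then $\Psi_{i,m}=0$ by Lemma \ref{bary}a) with the arms renumbered. So $\Psi=0$, which proves uniqueness.

Part a) follows, because the remaining reflections preserve the degree in the variable in question. For b) and c) it suffices to check invariance. Invariance under the arms follows from the symmetry and homogeneity of $h_n$ and the symmetry of \eqref{bcirc} in the quantities $aX$. The function in b) equals $\sum h_{m_1}(\ba_1')h_{m_2}(\ba_2')e_{(m_1,m_2,0)}$, which is fixed by $\sigma_0$ by \eqref{em}.

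For c) let $X'=X/z_0$. Then $XX'=yz_1z_2$, and $\varrho_0$ interchanges $X$ and $X'$. Put
$$\Theta_l=\Or[\mathbf 1_{\geq l}]=\sum_{m_1,m_2\geq 0}z_1^{m_1}z_2^{m_2}e_{(m_1,m_2,l)},\qquad\Theta_{-1}=0.$$
The difference $\Theta_l-XX'\Theta_{l-1}$ is the subsum with $\min(m_1,m_2,l)=0$. By \eqref{em}, $X^{-l}(\Theta_l-XX'\Theta_{l-1})$ is fixed by $\sigma_0$. Under the correspondence $\Or[b]\leftrightarrow\sum b_lU_lX^l$ it becomes
$$\mathcal L(X)\big(U_l-(X+X')U_{l-1}+XX'U_{l-2}\big),\qquad U_{-1}=U_{-2}=0.$$
The brackets are monic of degree $l$ in $\lambda$ with $\varrho_0$-invariant coefficients. The product $\prod_{a\in\ba_3'}\mathcal L(aX)$ is $\varrho_0$-invariant too, so it is a combination of the brackets with invariant coefficients. The corresponding sum of radial functions converges $v$-adically, and c) follows.

Modulo $v$ the function $h_n(\ba_i)$ is invariant, since $c_{i,m}=h_m(\ba_i')$. The uniqueness argument gives d) modulo $v$. Modulo $z_0$, the value $\Phi_{i,n}$ is invariant under the Weyl groups of the other two arms, hence independent of their variables. Setting these equal to $0$, we obtain d) modulo $z_0$ from a) and b). \qed

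\section{A Jacquet integral}\label{jacquet}

From now on all $r_i\geq2$. Let $G$ be the simply connected Chevalley group of the diagram, $B^-$ its negative Borel subgroup, and $\iota_\nu:{\rm SL}_2\to G$ the simple root homomorphisms. Put $u_\nu(c)=\iota_\nu\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)$ and $L=\iota_0({\rm SL}_2)$. Let $U$ be the product of the positive root subgroups other than that of $\alpha_0$. If $m\in L$ has top row $(a,b)$, put $x(m)=(a,b,-a-b)\in V$.

As an $L$-module, the abelianization of $U$ consists of three standard representations, with lowest weight vectors $u_i(1)$, and a trivial one for each node $(i,j)$ with $j\geq2$. Hence there is a homomorphism $\ell:U\to\mathbb G_a$ over $\Z$ with
$$\ell(m^{-1}u_i(c)m)=x_i(m)c,\qquad \ell(m^{-1}u_{(i,j)}(c)m)=c\quad(j\geq2).$$
Let $\psi$ be its composite with the standard character $\psi_0$ of $\mathbb A/\Q$. The pair $(U,\psi)$ belongs to the subregular orbit.

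Over any completion of $\Q$, let $I(\s)$ be the space of smooth functions with $\varphi(bg)=\chi_{\s}(b)\varphi(g)$ for $b\in B^-$, where $\chi_{\s}(\alpha_\nu^\vee(t))=|t|^{-1-s_\nu}$. For ${\rm SL}_2$ these are the functions of the top row that are homogeneous of degree $-1-s$. Define
$$J_\varphi(x(m))=\int_U\varphi(mu)\bar\psi(u)\,du.$$
This is homogeneous of degree $-1-s_0$ in $x$.

Now work over $\Q_p$, and let $\varphi^\circ$ be the spherical vector. We use the Gindikin--Karpelevich formula: the integral of $\varphi^\circ$ over the positive root subgroups other than that of a given $\alpha_\nu$ is
\begin{equation}\label{GK}
\prod_{\alpha>0,\ \alpha\neq\alpha_\nu}\frac{1-vz^\alpha}{1-z^\alpha},
\end{equation}
and it converges absolutely if $\Re s_\alpha>0$ for these $\alpha$. We also define the real regions
$$C=\{s_\nu>1\text{ for all }\nu\},\qquad C_\nu=\{|s_\nu|<2,\ s_\alpha>10\text{ for }\alpha>0,\ \alpha\neq\alpha_\nu\}.$$
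Note that $C_\nu$ is stable under $\varrho_\nu$.

\begin{prop}\label{exist}
The canonical function $\Phi$ exists. Its values lie in the ring $\Z[v,z][(1-vz^\alpha)^{-1}:\alpha>0]$, and $(\Phi_{i,n})_{n\geq0}$ has roots $\ba_i$. If all $\Re s_\nu>0$, its specialization $\Phi_p$ satisfies
$$J_{\varphi^\circ}(x)=\Phi_p(x;\s)\prod_{\alpha>0}(1-p^{-1-s_\alpha})$$
for primitive $x$. Here $\Phi_p(x;\s)=\lim_n\Phi_{i,n}$ if $x_i=0$.
\end{prop}

\textbf{Proof.} 1) \emph{A module of radial functions.} Let $\mathcal R$ be $\Z[v,z^{\pm1}]$ with $1-vz^\alpha$ inverted for all roots $\alpha$. Let $\mathcal V$ consist of the $\mathcal R$-valued radial functions for which $(\Phi_{i,n})_{n\geq0}$ has roots $\ba_i$ for each $i$. Equivalently, the coefficients in \eqref{c} lie in $\mathcal R$ and $(c_{i,m})_{m\geq1}$ has roots $\ba_i'$. To see this, note that $c_{i,m}=((1-yS)(S-1)\Phi_i)_{m-1}$, and that summing \eqref{c} introduces only the denominators $1-ya$ with $a\in\ba_i$.

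The first description shows that $\sigma_\nu$ preserves $\mathcal V$ and is the identity modulo $1-z_\nu$ for $\nu\neq0$. The second shows the same for $\nu=0$. Hence $\mathcal V$ is preserved by
$$\mathscr T_\nu=\frac{z_\nu}{1-z_\nu}\big(1-v-(1-vz_\nu)\sigma_\nu\big).$$

2) \emph{Intertwining operators.} Define $A_\nu:I(\varrho_\nu\s)\to I(\s)$, for $\Re s_\nu<0$, by
$$A_\nu\varphi(g)=\int_{\Q_p}\varphi\big(\iota_\nu\left(\begin{smallmatrix}c&-1\\1&0\end{smallmatrix}\right)g\big)\,dc,\quad\text{so that}\quad A_\nu\varphi^\circ=\frac{1-v/z_\nu}{1-1/z_\nu}\varphi^\circ.$$
Suppose that the restriction of $\varphi$ to $G(\Z_p)$ is independent of $\s$, and that $J_\varphi$ is given by $\Psi\in\mathcal V$ on primitive $x$ with $x_1x_2x_3\neq0$. We claim that $J$ continues to the region $\Re\s\in C_\nu$, $|\Re s_\nu|<1$, and that there
\begin{equation}\label{inter}
J_{A_\nu\varphi}=\frac{1-vz_\nu}{1-1/z_\nu}\,\sigma_\nu\Psi.
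\end{equation}

Let first $\nu=0$. By \eqref{GK} the integral converges absolutely in the region, and Fubini's theorem gives $J_{A_0\varphi}=A_0J_\varphi$, with the ${\rm SL}_2$ operator on the right. This operator multiplies $e_0=(1-y)^{-1}$ by the factor in \eqref{inter}. The function $e_{i,m}$ is the translate of $e_0$ by a matrix of determinant $p^m$, which contributes a further factor $z_0^{-m}$. The expansion \eqref{c} converges uniformly, so \eqref{inter} follows.

Now let $\nu\neq0$. Let $U'$ be $U$ with the root subgroup of $\alpha_\nu$ omitted. For $m\in L(\Z_p)$ we have
$$J_\varphi(x(m))=\int_{U'}\mathcal W(um)\bar\psi(m^{-1}um)\,du,\qquad \mathcal W(g)=\int\varphi(u_\nu(c)g)\bar\psi_0(ac)\,dc,$$
where $a=x_i(m)$ if $\nu=i$, and $a=1$ otherwise. The inner integral is a Jacquet integral on ${\rm SL}_2$. It is entire in $s_\nu$, and bounded on ${\rm SL}_2$ for $|\Re s_\nu|<1$. Hence $\mathcal W$ is majorized by the spherical vector at the point $\s'\in\Re\s+\R\alpha_\nu$ with $s'_\nu=-1$. Enlarging $U'$ to $U'u_0(\Z_p)$, we see from \eqref{GK} that the outer integral converges absolutely.

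By uniqueness of Whittaker functionals, $A_\nu$ multiplies $\mathcal W$ by a scalar. The spherical vector has $\mathcal W(1)=(1-vz_\nu)h_n(1,z_\nu)$ with $n={\rm ord}_p(a)$. So the scalar is $z_\nu^n(1-vz_\nu)/(1-1/z_\nu)$, which is \eqref{inter}.

3) \emph{The recursion.} Let $P$ be the standard parabolic subgroup with unipotent radical $U$. For a minimal representative $\varrho$ of $W/\langle\varrho_0\rangle$, let $\varphi_\varrho$ be the vector whose restriction to $G(\Z_p)$ is the characteristic function of $B^-\varrho P$ modulo $p$. Then $\varphi^\circ=\sum\varphi_\varrho$, and $J_{\varphi_1}=1$ by the Iwahori factorization.

Suppose that $\varrho_\nu\varrho$ is a longer minimal representative. Modulo $p$, a line $B^-\backslash B^-\iota_\nu({\rm SL}_2)g$ either misses the cells of $\varrho$ and $\varrho_\nu\varrho$, or has $p$ points in the first and one in the second. On ${\rm SL}_2$, the operator $A_\nu$ maps the characteristic function of the $p$ points to the function that equals $1$ at the remaining point and $(1-v)/(1-1/z_\nu)$ elsewhere. Therefore
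$$\varphi_{\varrho_\nu\varrho}=A_\nu\varphi_\varrho+\frac{(1-v)z_\nu}{1-z_\nu}\varphi_\varrho.$$
By \eqref{inter} and induction, $J_{\varphi_\varrho}=\mathscr T_\varrho1$, where $\mathscr T_\varrho$ is the product of the $\mathscr T_\nu$ along a reduced word. We define
\begin{equation}\label{finite}
\Phi=\prod_{\alpha>0}(1-vz^\alpha)^{-1}\sum_{\varrho\in W/\langle\varrho_0\rangle}\mathscr T_\varrho1\in\mathcal V.
\end{equation}
The formula for $J_{\varphi^\circ}$ follows, at $x_i=0$ by continuity.

4) \emph{The function $\Phi$ is canonical.} Applying \eqref{inter} to $\varphi^\circ$ gives $\sigma_\nu\Phi=\Phi$ for $v=1/p$ and all odd $p$, hence identically. By \eqref{GK}, $J_{\varphi^\circ}(x)$ is holomorphic in $0<|z_\nu|<1$ and tends to $1$ as $z\to0$. For $\alpha<0$ the irreducible hypersurface $z^\alpha=p$ meets this domain for every $p$, so the denominator $1-vz^\alpha$ cancels. The limit excludes negative powers of the $z_\nu$ and gives the normalization. \qed

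\medskip
Let $\mathcal R^+$ be $\Z[v,z]$ with all $1-v^jz^\beta$ inverted, where $j\geq1$ and $\beta_\nu\geq0$. A fixed element of $\mathcal R^+$ is $\ll p^{O(\delta)}$ if all $\Re s_\nu\geq-\delta$. Hence a sequence with roots $\ba_i$ and values in $\theta\mathcal R^+$ satisfies
\begin{equation}\label{est}
u_n\ll|\theta|(n+1)^{r_i}p^{O(\delta(n+1))}
\end{equation}
in this region. The power of $p$ can be dropped if all $\Re s_\nu\geq0$.

By Lemma \ref{canon}d), this applies to $\Phi_{i,n}-h_n(\ba_i)$ with $\theta=y$. So the terms of \eqref{Z} with $x_1x_2x_3\neq0$ converge absolutely for $\Re s_\nu\geq-\delta$ and $\Re s_0\geq2$. The Euler product at $x_i=0$ converges if moreover $\Re s_\nu>1$ on the $i$-th arm.

\section{Proof of Theorem \ref{thm1}}\label{eis}

Let $\varphi\in I(\s)$ be an adelic section that is spherical at all primes. Let $\phi$ be its restriction to the maximal compact subgroup $K$ of $G(\R)$. For $\Re\s\in C$ put
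$$E^*(g,\phi,\s)=\prod_{\alpha>0}\zeta(1+s_\alpha)\sum_{\gamma\in B^-(\Q)\backslash G(\Q)}\varphi(\gamma g).$$
The series converges absolutely \cite{La}. We need its continuation for smooth vectors and with polynomial bounds, so we include the argument.

\begin{lemma}\label{cont}
The function $\prod_{\alpha>0}(s_\alpha-1)E^*(g,\phi,\s)$ is entire. For $|\Re\s|\leq B$ and $g$ in a compact subset of $G(\R)$, it is $O((1+|\s|)^A\|\phi\|_{C^A})$ with $A=A(B)$.
\end{lemma}

\textbf{Proof.} Let $H$ be even and homogeneous of degree $-1-s$ on $\R^2$, and let $\Lambda$ be a lattice of covolume $D$. By Poisson summation, $\sum_{0\neq x\in\Lambda}H(x)$ is holomorphic except for a simple pole at $s=1$, and
\begin{equation}\label{epstein}
\sum_{0\neq x\in\Lambda}H(x)=D^{-s}\sum_{0\neq x\in\Lambda}\widehat H(x).
\end{equation}
The transform multiplies the harmonic $e^{2in\theta}$ by $\pi^s\Gamma(|n|+\frac{1-s}2)/\Gamma(|n|+\frac{1+s}2)$. This is holomorphic for $\Re s<1$, with polynomial growth in $n$ and $s$ in vertical strips. If $D=1$ and $|\Re s|\leq2$, then $(s-1)$ times \eqref{epstein} is
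\begin{equation}\label{maj}
\ll(1+|s|)^5\|H\|_{C^4}\sum_{0\neq x\in\Lambda}|x|^{-4}.
\end{equation}
For this, cut the sum smoothly at $|x|\asymp1$, apply Poisson summation to the outer part, and integrate by parts four times.

Now sum the Eisenstein series first over $\iota_\nu({\rm SL}_2(\Z))$. Together with $\zeta(1+s_\nu)$, the inner sum is half of a lattice sum as above. By \eqref{maj} the outer sum is majorized by the spherical Eisenstein series at the point $\s'\in\Re\s+\R\alpha_\nu$ with $s'_\nu=3$. This point lies in $C$ if $\Re\s\in C_\nu$. So $(s_\nu-1)E^*$ continues to the tube over $C_\nu$, with a bound of the required shape. There we have
$$E^*(g,\phi,\s)=E^*(g,\mathscr F_\nu\phi,\varrho_\nu\s),$$
where $\mathscr F_\nu$ is the above transform along the circles $\iota_\nu({\rm SO}_2)k$, $k\in K$.

For each $\varrho'\neq1$ in $W$ choose one factorization $\varrho'=\varrho\varrho_\nu$ with $\varrho$ shorter. The functional equation continues $E^*$ inductively from $\varrho C$ through $\varrho C_\nu$ to $\varrho'C$. The transforms already applied on the way to $\varrho C$ are evaluated at $s_\alpha$ with $\alpha>0>\varrho^{-1}\alpha$. These have real part below $-1$ on all three sets, so the only new pole is at $s_{\varrho\alpha_\nu}=1$, and $\varrho\alpha_\nu>0$. The chosen sets $\varrho C_\nu$ are pairwise disjoint, and each meets only the two translates of $C$ that it joins. Hence the continuation is single-valued.

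The union of all these sets is connected, and its convex hull is the whole space. Take a connected, relatively compact open subset whose convex hull contains the ball of radius $B$. On the tube over it, our function becomes bounded after division by $\prod_\nu(M+s_\nu)^A$ with $M$ and $A$ large. By Bochner's theorem \cite[Theorem 2.5.10]{Ho} the quotient $F$ extends to the convex hull. It keeps its bound, because $1/(F-c)$ extends whenever $|c|>\sup|F|$. \qed

\medskip
The set $\Omega=B^-LU$ is Zariski open, and $B^-\backslash\Omega\cong\mathbb P^1\times U$. Fix $\eta\in C_c^\infty(U(\R))$ with $\int\eta\bar\psi=1$. Define the real component of $\varphi$ by
$$\varphi_\infty(bmu)=\chi_{\s}(b)H(x(m))\eta(u)$$
on $\Omega(\R)$, and by $0$ elsewhere. Its support is compact in $B^-\backslash\Omega(\R)$, so it is smooth. Its restriction $\phi_{H,\s}$ to $K$ is holomorphic in $\s$, with $C^A$-norm $\ll(1+|\s|)^A\|H\|_{C^A}$ in vertical strips.

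At points of $U(\mathbb A)$, only $\gamma\in\Omega(\Q)$ contribute to the Eisenstein series. The $U(\Q)$-orbits on $B^-(\Q)\backslash\Omega(\Q)$ are free, and they are indexed by the primitive vectors $\pm x(m)$ with $m\in L(\Z)$. Unfolding and Proposition \ref{exist} give, for $\Re\s\in C$,
\begin{equation}\label{unfold}
\int_{U(\Z)\backslash U(\R)}E^*(u,\phi_{H,\s},\s)\bar\psi(u)\,du=Z(\s,H).
\end{equation}
This is a), and b) follows from Lemma \ref{cont}.

The functional equations for the arms hold term by term for $\Re s_0>3$ and small arm variables, since $\sigma_\nu\Phi=\Phi$. For the central one, \eqref{c} gives
$$Z(\s,H)=\frac12\sum_{\mathbf d}c(\mathbf d,\s)\sum_{0\neq x\in V(\Z),\ d_i\mid x_i}H(x),$$
where $d_1,d_2,d_3$ are pairwise coprime and $c(\mathbf d,\varrho_0\s)=(d_1d_2d_3)^{-s_0}c(\mathbf d,\s)$. By Lemma \ref{canon}, $c_0-1$ and $c_{i,m}$ vanish when the arm variables $z_\nu$ do. So the $\mathbf d$-sum converges rapidly if $-1<\Re s_0<2$ and the other real parts are large. Now \eqref{epstein} completes the proof. \qed

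\section{Local factors}\label{local}

In this and the next two sections $\mathbf r=(3,2,k-2)$, which is of type $E_{k+1}$. Write $T=z_{(1,2)}$ and $\Or_{i,m}(\n)=\sum_{m\leq l\leq n_i}z_i^l$.

\begin{lemma}\label{decomp}
There is a unique expansion
$$\Phi=\Or[b]+\sum_{m\geq1}\gamma_m\Or_{1,m}+\gamma'\Or_{2,1}.$$
The sequences $b$ and $b^\circ$ have roots $\ba_3$ and values in $\mathcal R^+$. Moreover
$$b_0\in1+y\mathcal R^+,\quad b_l-b_l^\circ\in vT\mathcal R^+,\quad \gamma_m\in T^m(1+vz_1^{-2}\mathcal R^+),\quad\gamma'\in vTz_2^{-1}\mathcal R^+,$$
and $\gamma_m=T^{m-2}\gamma_2$ for $m\geq2$. We have $\varrho_1\gamma_m=z_1^m\gamma_m$ and $\varrho_2\gamma'=z_2\gamma'$; in all other cases $\varrho_1$ and $\varrho_2$ fix the coefficients.
\end{lemma}

\textbf{Proof.} The values with $n_1=n_2=0$ require $(\Phi_{3,n})_n=\rho(yS)b$, where
$$\rho(Y)=\sum_dh_d(1,z_1)h_d(1,z_2)Y^d=\frac{1-z_1z_2Y^2}{(1-Y)(1-z_1Y)(1-z_2Y)(1-z_1z_2Y)}.$$
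On the free $\mathcal R^+$-module of sequences with roots $\ba_3$, all five factors of $\rho(yS)$ have unit determinant. This determines $b$, with values in $\mathcal R^+$ and $b_0\equiv\Phi_0\equiv1$ modulo $y$. The values of $\Or[b]$ involve the same denominators, so they lie in $\mathcal R^+$ as well.

Put $\Psi=\Phi-\Or[b]$. For $i=1,2$ the sequence $\Or[b]_{i,n}$ has roots $(1,z_i)$. Since $\Psi_0=0$, the expansion holds precisely for
$$z_2\gamma'=\Psi_{2,1},\quad z_1\gamma_1=\Psi_{1,1},\quad z_1^m\gamma_m=\Phi_{1,m}-(1+z_1)\Phi_{1,m-1}+z_1\Phi_{1,m-2}\quad(m\geq2).$$
The last sequence has the single root $z_1T$. Modulo $T$, Lemma \ref{canon}a) and c) give $b=b^\circ$ and $\Psi=0$. Modulo $v$, part d) gives $b=b^\circ$, $\gamma_m=T^m$ and $\gamma'=0$. The behaviour under $\varrho_1,\varrho_2$ follows from uniqueness, since $\sigma_i\Or[b]=\Or[\varrho_ib]$ and $\sigma_i\Or_{i,m}=z_i^{-m}\Or_{i,m}$.

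It remains to show that $T^2$ divides $\Gamma=z_1^2\gamma_2$. We have $\varrho_1\Gamma=z_1^{-2}\Gamma$, and $\Gamma$ is fixed by the second and third arms. By \eqref{c},
$$(1-yz_1T)\Gamma=c_{1,2}-z_1c_{1,1},$$
and $\varrho_0$ multiplies the right side by $z_0^2$. As $T\mid\Gamma$, the part of $\Gamma$ that is linear in $T$ inherits all these relations. It vanishes by Lemma \ref{bary}b) with $m=2$, applied to the coefficient of each power of $v$. \qed

\medskip
We now restrict $\s$ to
\begin{equation}\label{su}
s_1=u_1+u_2,\quad s_2=u_2-u_1,\quad s_0=u_3-u_2,\quad s_{(1,2)}=w,\quad s_{(3,j)}=0,
\end{equation}
so that $T=p^{-w}$ and $X=p^{-1/2-u_3}$. For pairwise coprime $q_1,q_2,n$ with $q_2$ squarefree, put
\begin{gather*}
\mathcal C(q_1,q_2,n;\s)=\prod_{p^m\|q_1}\gamma_m\prod_{p\mid q_2}\gamma'\prod_{p\nmid q_1q_2}b_{{\rm ord}_p(n)},\\
\mathcal D_{q_1,q_2,n}(\s,H)=\sum_{x_1+x_2=n}H(x_1,x_2,-n)\,\varsigma_{q_1}(x_1,s_1)\,\varsigma_{q_2}(x_2,s_2).
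\end{gather*}
Here $\varsigma_q(x,s)=\sum_{q\mid c\mid x}c^{-s}$, and in particular $\varsigma_q(0,s)=q^{-s}\zeta(s)$. If $H$ vanishes on $x_3=0$, multiplying out Lemma \ref{decomp} gives
\begin{equation}\label{CD}
Z(\s,H)=\sum_{q_1,q_2,n}\mathcal C(q_1,q_2,n;\s)\mathcal D_{q_1,q_2,n}(\s,H).
\end{equation}
This holds for $\Re s_0\geq2$ and large $\Re w$, first for $1<\Re s_1,\Re s_2<2$, and then by \eqref{est} and continuation for $-\delta<\Re s_1,\Re s_2<2$. The lemma also gives
\begin{equation}\label{Csym}
\mathcal C(q_1,q_2,n;\varrho_i\s)=q_i^{-s_i}\mathcal C(q_1,q_2,n;\s),\qquad i=1,2.
\end{equation}

\section{A relative trace formula}\label{rtf}

For $ad-bc>0$ let $F(a,b,c,d)=(ad-bc)^{\kappa/2}(a+d+i(b-c))^{-\kappa}$. Put
$$\mathcal I(q_1,q_2,n)=\int_0^\infty\!\!\int_0^\infty\sum_{\substack{ad-bc=n\\ q_1\mid c,\ q_2\mid d}}F\Big(\frac a\xi,\frac b\eta,c\eta,d\xi\Big)\eta^{s_1}\xi^{s_2}\,d^\times\eta\,d^\times\xi.$$

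\subsection{The spectral side}
The function $F$ is a matrix coefficient of the discrete series of weight $\kappa$. So the sum is the automorphic kernel of an operator on cusp forms of weight $\kappa$ (see \cite{RR}), evaluated at ${\rm diag}(\eta\xi,1)$ and ${\rm diag}(\eta/\xi,1)$. The test function at $p$ is the characteristic function of
\begin{itemize}
\item the integral matrices with determinant in $n\Z_p^\times$, if $p\nmid q_1q_2$;
\item $K_0(p^m)$, if $p^m\|q_1$;
\item $K_0(p)\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, if $p\mid q_2$.
\end{itemize}
Hecke's integral and the Rankin--Selberg formula for the norm \cite[Section 2.2]{MV} give
\begin{equation}\label{spec}
\begin{split}
\mathcal I(q_1,q_2,n)=c_\kappa\sum_{q\mid q_1q_2}\sum_{f\in\mathcal B^*_\kappa(q)}&\frac{L(\frac12+u_1,f)L(\frac12+u_2,f)}{L(1,\Ad f)}\\
&\times\sqrt n\lambda_f(n)\prod_{p^m\|q_1}\omega_m\prod_{p\mid q_2}\omega'.
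\end{split}
\end{equation}
Here $c_\kappa$ is a non-zero constant times $\prod_{j=1}^2(2\pi)^{-u_j}\Gamma(\kappa/2+u_j)$, and
$$\omega_m=\frac{L_p(1,\Ad f)}{p^m}\sum_{\mathcal W}\frac{\int\mathcal W(a)|a|^{u_2}d^\times a}{L_p(\frac12+u_2,f)}\cdot\frac{\int\overline{\mathcal W}(a)|a|^{u_1}d^\times a}{L_p(\frac12+u_1,f)}.$$
The sum runs over an orthonormal basis of the $K_0(p^m)$-fixed vectors in the Kirillov model, and $\Z_p^\times$ has volume one.

Let $c={\rm ord}_p(q)$. The fixed vectors are spanned by the translates $\mathcal W_0(a/p^j)$, $0\leq j\leq m-c$, of the newvector. By Deligne's bound, $|L_p(\frac12+it,f)|\asymp1$. So by Parseval's identity the eigenvalues of their Gram matrix are $\asymp1$. For $|u_1|,|u_2|\leq\delta$ it follows that
\begin{equation}\label{omega}
\omega_m\ll(m-c+1)p^{-m+O(\delta m)},\qquad \omega_c=p^{-c}(1+O(1/p))\quad(c\geq1),
\end{equation}
and $\omega_m=0$ for $m<c$. The factor $\omega'$ is obtained from $\omega_1$ by inserting the Atkin--Lehner involution, which is unitary, and a factor $p^{\pm u_1}$. It vanishes for $c\geq2$ and obeys the same upper bound as $\omega_1$. At $u_1=u_2=0$ these bounds hold with $\delta=0$.

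\subsection{The geometric side}

\begin{lemma}\label{geom}
Let $\kappa$ be sufficiently large in terms of $A$. For $0<|s_1|,|s_2|<\delta$ and $|u_3|<4$ there are functions $H_0,H_1,H_2$ of class $C^A$ such that
$$\frac{\mathcal I(q_1,q_2,n)}{n^{1+u_3}}=\mathcal D_{q_1,q_2,n}(\s,H_0)+\sum_{i=1}^2q_i^{-s_i}\mathcal D_{q_1,q_2,n}(\varrho_i\s,H_i).$$
They vanish on $x_3=0$, are holomorphic in $u_1,u_2,u_3$, and do not depend on $w,q_1,q_2,n$.
\end{lemma}

\textbf{Proof.} For $x_3<0$ and $x_1x_2\neq0$ put
$$H(\pm x)=|x_3|^{-1-u_3}\int_{\R^\times}\!\int_{\R^\times}F\Big(\frac{x_2}\xi,-\frac{x_1}\eta,\eta,\xi\Big)|\eta|^{s_1}|\xi|^{s_2}\,d^\times\eta\,d^\times\xi.$$
This is homogeneous of degree $-1-s_0$. Since
$$|a+d+i(b-c)|^2=a^2+b^2+c^2+d^2+2(ad-bc),$$
it is smooth away from the three lines. On either side of $x_3=0$ it is $|x_3|^{\kappa/2-1-u_3}$ times a smooth function, so it is of class $C^A$ there.

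Near $x_1=0$ we carry out the $\xi$-integral first. Let
$$\phi(b,c)=\int_{\R^\times}\big(x_2/\xi+\xi+i(b-c)\big)^{-\kappa}|\xi|^{s_2}d^\times\xi,\qquad x_2>0.$$
This is a smooth function of $b-c$ with integral zero, and all its derivatives are $\ll(1+|b-c|)^{1-\kappa}$. We use the standard germ expansion
\begin{equation}\label{germ}
\int_{\R^\times}\phi(-x_1/\eta,\eta)|\eta|^{s_1}d^\times\eta=G_0(x_1)+|x_1|^{s_1}G_1(x_1),
\end{equation}
with $G_0,G_1$ of class $C^A$ and holomorphic in $s_1\neq0$.

To verify it, note that the part of $\phi$ supported away from the origin contributes a smooth function to $G_0$ or, after $\eta\mapsto-x_1/\eta$, to $G_1$. Near the origin, Taylor's formula writes $\phi$ as a finite sum of terms $(bc)^j\phi_1(b)\phi_2(c)$, where $\phi_1,\phi_2\in C_c^\infty(\R)$ and one of them is $1$ near $0$, plus a multiple of $(bc)^{A+2}$. The remainder contributes a $C^A$ function. In the other terms, writing the cut-off $\phi_l$ as $1-(1-\phi_l)$ separates a Tate integral from a smooth function. Letting $x_1\to0$ with $\pm\Re s_1>0$, we find
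$$G_0(0)=\int\phi(0,\eta)|\eta|^{s_1}d^\times\eta,\qquad G_1(0)=\int\phi(\eta,0)|\eta|^{-s_1}d^\times\eta,$$
both understood by continuation in $s_1$.

The same applies near $x_2=0$. A partition of unity on the circle now gives
$$H=H_0+|x_1|^{s_1}H_1+|x_2|^{s_2}H_2,$$
where $H_i$ is supported near $x_i=0$ for $i=1,2$.

It suffices to prove the identity for $\Re s_1,\Re s_2>0$. Group the matrices by $x_1=-bc$ and $x_2=ad$. Those with $x_1x_2\neq0$ give an absolutely convergent expression, and contribute $H(x)\varsigma_{q_1}(x_1,s_1)\varsigma_{q_2}(x_2,s_2)$ to the left side. This matches the right side, because $q^{-s}\varsigma_q(x,-s)=|x|^s\varsigma_q(x,s)$.

The matrices with $bc=0$ contribute $n^{\kappa/2-1-u_3}\varsigma_{q_2}(n,s_2)$ times
$$\int_0^\infty\Big(\sum_{0\neq c\in q_1\Z}\phi(0,c\eta)+\sum_{b\in\Z}\phi(b/\eta,0)\Big)\eta^{s_1}d^\times\eta,$$
where $x_2=n$. By Poisson summation and the vanishing integral of $\phi$, both sums are bounded as $\eta\to0$ and decay as $\eta\to\infty$. Their Mellin transforms are $q_1^{-s_1}\zeta(s_1)G_0(0)$ and $\zeta(-s_1)G_1(0)$. These give exactly the terms $x_1=0$ on the right side. The case $ad=0$ is symmetric. \qed

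\section{Proof of Theorem \ref{thm2}}

For $f\in\mathcal B^*_\kappa(q)$ and $c={\rm ord}_p(q)$ define
\begin{equation}\label{Sp}
\Sg_p(f,\mathbf u,w)=\frac{p^{c(1+w)}}{L_p(\frac12+u_3,f)^{k-2}}\Big(\mathbf 1_{c=0}\sum_{l\geq0}b_l\lambda_f(p^l)X^l+\sum_{m\geq1}\gamma_m\omega_m+\gamma'\omega'\Big),
\end{equation}
and put $\Sg_p(f,w)=\Sg_p(f,\mathbf 0,w)$.

\medskip
\textbf{Proof of Lemma \ref{lem1}.} Let $\mathbf u=\mathbf 0$ and $|T|\leq1$. If $c=0$, the first sum in \eqref{Sp} is $L_p(\frac12,f)^{k-2}+O(|T|/p)$ by \eqref{bcirc}, \eqref{est} and Lemma \ref{decomp}. The other terms are $O(|T|/p)$ by \eqref{omega}. If $c\geq1$, the bracket is divisible by $T^c$. Its term $m=c$ is $(T/p)^c(1+O(1/p))$, the remaining terms are $O(|T|^cp^{-c-1})$, and $L_p(\frac12,f)=1+O(1/p)$. \qed

\medskip
The same estimates and the convexity bound show that
$$\mathscr Z_k(\mathbf u,w)=\sum_q\sum_{f\in\mathcal B^*_\kappa(q)}\frac{L(\frac12+u_1,f)L(\frac12+u_2,f)L(\frac12+u_3,f)^{k-2}}{q^{1+w}L(1,\Ad f)}\prod_p\Sg_p(f,\mathbf u,w)$$
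is holomorphic for $|u_1|,|u_2|<\delta$, $\Re u_3>-\delta$ and $\Re w$ larger than an absolute constant.

Choose $A$ by Theorem \ref{thm1}b) for a strip that is wide enough to contain $\Re w=-B$ and points of this region. Then choose $\kappa$ by Lemma \ref{geom}. For $u_3$ near $3$, multiply the identity of Lemma \ref{geom} by $\mathcal C(q_1,q_2,n;\s)$ and sum. By \eqref{spec} on the left, and \eqref{CD} and \eqref{Csym} on the right,
\begin{equation}\label{final}
c_\kappa\mathscr Z_k(\mathbf u,w)=Z(\s,H_0)+Z(\varrho_1\s,H_1)+Z(\varrho_2\s,H_2).
\end{equation}
By analytic continuation this holds at $u_3=0$, which we assume from now on.

Let $\Pi(\s)=\prod(s_\alpha-1)$, taken over the positive roots that involve the node $(1,2)$. This product is invariant under $\varrho_1$ and $\varrho_2$. All other roots have $s_\alpha=O(\delta)$ and cause no poles. By Theorem \ref{thm1}b), $\Pi(\s)$ times the right side of \eqref{final} is holomorphic in $w$ with polynomial growth in our strip, uniformly on the torus $|s_1|=|s_2|=\delta/2$.

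Divide by $c_\kappa$ and take the mean value over this torus. For large $\Re w$ the result is the value of $\Pi(\s)\mathscr Z_k(\mathbf u,w)$ at $\mathbf u=\mathbf 0$. The node $(1,2)$ has coefficient one in $16$, $32$, $64$ positive roots of $E_6$, $E_7$, $E_8$, coefficient two in $0$, $1$, $14$ of them, and never a larger coefficient. This gives the asserted continuation. The asymptotic formula follows by Mellin inversion, on moving the contour to $\Re w=-B$. \qed

\section{Proofs of Theorems \ref{thm3} and \ref{thm4}}\label{last}

\subsection{Proof of Theorem \ref{thm3}}
Take $\mathbf r=(3,r,2)$, $s_3=w$, $s_0=2u$ and all other $s_\nu=0$. Write $T=z_3$. The function
$$H(x)=|x_1x_2|^{-1/2-u}\int_\R h(t)|x_1/x_2|^{-it}dt$$
is smooth and vanishes near $x_1x_2=0$. The sequence $\Phi_{3,j}$ has roots $(1,T)$, so $\Phi_{3,j}-\Phi_{3,j-1}=\gamma T^{j-1}$. Lemma \ref{canon} gives $\gamma\in T+vT\mathcal R^+$. Put
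$$\eta_c=\sum_{j\geq c}\frac{\gamma T^{j-1}}{p^j(1-1/p)}=(T/p)^c(1+O(1/p)),\qquad c\geq1.$$

For large $\Re u$ and $\Re w$, write $(x_1,x_2)=(m,\mp n)$ in \eqref{Z}, with $m,n$ coprime and positive. Detect the conditions $p^j\mid m\mp n$ by characters modulo $p^j$, and group these by conductor. The two signs select the even characters, and we obtain
$$Z(\s,H)=2\sum_q\ \sideset{}{^*}\sum_{\substack{\chi\bmod q\\ \chi(-1)=1}}\int_\R h(t)\prod_{p^c\|q}\eta_c\prod_{p\nmid q}\mathcal E_p\,dt,$$
where
$$\mathcal E_p=\Phi_0+\eta_1+\sum_{n\geq1}(\Phi_{1,n}Y^n+\Phi_{2,n}Y'^n),\qquad Y=\frac{\chi(p)}{p^{1/2+u+it}},\quad Y'=\frac{\bar\chi(p)}{p^{1/2+u-it}}.$$
Since $YY'=y$, Lemma \ref{canon}a) and b) give $\mathcal E_p=(1-Y)^{-3}(1-Y')^{-r}$ at $T=0$. Define
$$\Sg_p=(1-Y)^3(1-Y')^r\mathcal E_p\quad(p\nmid q),\qquad \Sg_p=(p/T)^c\eta_c\quad(p^c\|q),$$
and let $\Sg_p(\chi,t,w)$ be the value at $u=0$. For $i=1,2$ the difference between $\Phi_{i,n}$ and its value at $T=0$ lies in $vT\mathcal R^+$ and has roots $\ba_i$. So for $p\nmid q$ the function $\Sg_p-1$ is a polynomial in $Y,Y'$ of bounded degree, with coefficients $O(|T|/p)$. This gives the bounds of Lemma \ref{lem1}.

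For large $\Re w$ we continue to $u=0$. Only the term $q=1$ picks up residues, at $it=\pm(1/2-u)$, and these vanish at $u=0$ by the assumption on $h$. Hence $Z(\s,H)=2\sum_N\mathcal N_r(N)N^{-1-w}$. The node $3$ has coefficient $2,2,3$ in the highest root of $E_6,E_7,E_8$. Theorem \ref{thm1}b) and Mellin inversion complete the proof. \qed

\subsection{Proof of Theorem \ref{thm4}}
Take $s_0=s$ and all other $s_\nu=0$. For coprime $a,b\geq1$ define
\begin{equation}\label{tau}
\sum_{d\geq1}\frac{\tau_{\mathbf r}(da,db)}{d^{1+s}}=\prod_p\Phi_p\big((a,b,-a-b);\s\big).
\end{equation}
By Lemma \ref{canon}d) and \eqref{est} we have $\Phi_{i,n}=\tau_{r_i}(p^n)+O((n+1)^{r_i}|z_0|/p)$ for $|z_0|\leq1$. Cauchy's estimate gives the stated properties of $\tau_{\mathbf r}$.

Put $H_s(\pm x)=\int_0^\infty\Psi(tx_1,tx_2)t^s\,dt$ for $x_1,x_2>0$, and $H_s=0$ elsewhere. This vanishes near the three lines, and its $C^A$-norms decay rapidly in vertical strips. By Mellin inversion the sum in the theorem equals
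$$\int_{(2)}Z(\s,H_s)Q^{1+s}\frac{ds}{2\pi i}.$$
By Theorem \ref{thm1}b) we may move the contour arbitrarily far to the left. The poles are at most at $s=1/j$ with $j\leq J$, since $J$ is the coefficient of $\alpha_0$ in the highest root. \qed

\begin{thebibliography}{HKLW}
\bibitem[BCL]{BCL} S. Baluyot, V. Chandee, X. Li, \emph{Low-lying zeros of a large orthogonal family of automorphic $L$-functions}, arXiv:2310.07606.
\bibitem[BB]{BB} J. Beineke, D. Bump, \emph{Moments of the Riemann zeta function and Eisenstein series I}, J. Number Theory 105 (2004).
\bibitem[Bl]{Bl} V. Blomer, \emph{On triple correlations of divisor functions}, Bull. Lond. Math. Soc. 49 (2017).
\bibitem[BK]{BK} V. Blomer, R. Khan, \emph{Twisted moments of $L$-functions and spectral reciprocity}, Duke Math. J. 168 (2019).
\bibitem[BBL]{BBL} B. Brubaker, D. Bump, A. Licata, \emph{Whittaker functions and Demazure operators}, J. Number Theory 146 (2015).
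\bibitem[CS]{CS} W. Casselman, J. Shalika, \emph{The unramified principal series of $p$-adic groups II}, Compositio Math. 41 (1980).
\bibitem[CLMR]{CLMR} V. Chandee, X. Li, K. Matom\"aki, M. Radziwi\l\l, \emph{The eighth moment of Dirichlet $L$-functions II}, arXiv:2307.13194.
\bibitem[CG]{CG} G. Chinta, P. Gunnells, \emph{Weyl group multiple Dirichlet series constructed from quadratic characters}, Invent. Math. 167 (2007).
\bibitem[Co]{Co} J. B. Conrey, \emph{The mean-square of Dirichlet $L$-functions}, arXiv:0708.2699.
\bibitem[CIS]{CIS} J. B. Conrey, H. Iwaniec, K. Soundararajan, \emph{The sixth power moment of Dirichlet $L$-functions}, Geom. Funct. Anal. 22 (2012).
\bibitem[CB]{CB} W. Crawley-Boevey, \emph{On matrices in prescribed conjugacy classes with no common invariant subspace and sum zero}, Duke Math. J. 118 (2003).
\bibitem[DGH]{DGH} A. Diaconu, D. Goldfeld, J. Hoffstein, \emph{Multiple Dirichlet series and moments of zeta and $L$-functions}, Compositio Math. 139 (2003).
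\bibitem[DW]{DW} A. Diaconu, I. Whitehead, \emph{On the third moment of $L(\frac12,\chi_d)$ II: the number field case}, J. Eur. Math. Soc. 23 (2021).
\bibitem[H\"o]{Ho} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, North-Holland, 1990.
\bibitem[HKLW]{HKLW} T. Hulse, C. I. Kuan, D. Lowry-Duda, A. Walker, \emph{Triple correlation sums of coefficients of cusp forms}, arXiv:1911.09216.
\bibitem[Ja]{Ja} H. Jacquet, \emph{Sur un r\'esultat de Waldspurger}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem[JR]{JR} D. Jiang, S. Rallis, \emph{Fourier coefficients of Eisenstein series of the exceptional group of type $G_2$}, Pacific J. Math. 181 (1997).
\bibitem[KY]{KY} E. M. K\i ral, M. Young, \emph{The fifth moment of modular $L$-functions}, J. Eur. Math. Soc. 23 (2021).
\bibitem[KMV]{KMV} E. Kowalski, P. Michel, J. VanderKam, \emph{Mollification of the fourth moment of automorphic $L$-functions and arithmetic applications}, Invent. Math. 142 (2000).
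\bibitem[La]{La} R. P. Langlands, \emph{On the functional equations satisfied by Eisenstein series}, Lecture Notes in Math. 544, Springer, 1976.
\bibitem[MV]{MV} P. Michel, A. Venkatesh, \emph{The subconvexity problem for ${\rm GL}_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Mo]{Mo} Y. Motohashi, \emph{An explicit formula for the fourth power mean of the Riemann zeta-function}, Acta Math. 170 (1993).
\bibitem[RR]{RR} D. Ramakrishnan, J. Rogawski, \emph{Average values of modular $L$-series via the relative trace formula}, Pure Appl. Math. Q. 1 (2005).
\bibitem[Se]{Se} N. Seiberg, \emph{Five dimensional SUSY field theories, non-trivial fixed points and string dynamics}, Phys. Lett. B 388 (1996).
\bibitem[Ya]{Ya} L. Yang, \emph{Symmetric spectral reciprocity for ${\rm GL}(2)$ and uniform subconvexity}, arXiv:2607.04476.
\end{thebibliography}

\end{document}
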